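# From Kepler to Boltzmann: hard spheres on closed orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ hard spheres of diameter $\varepsilon$ revolving around a central mass, in the optically thin regime $N\varepsilon^2\to0$, where a particle makes a diverging number of revolutions between two collisions. Since the work of Öpik, such swarms have been described by averaging the collision rate along Kepler orbits. We derive the corresponding orbit-averaged Boltzmann equation from Newton's laws, on a fraction of the mean free time, without precession or noise. We also find its exact range of validity: it holds for all admissible data if and only if $N\varepsilon\to\infty$.

Two particles which have collided come back to the same point at every revolution. The threshold is set by the resonances between their periods.

## 1. The optically thin limit

### 1.1. The particle system

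Fix $0<R_0<R_1$, and set $\Omega:=\{x\in\mathbf R^3:\ R_0<|x|<R_1\}$ and $\mathcal P:=\Omega\times\mathbf R^3$. We study $N$ spheres of diameter $\varepsilon$, with states $z_i=(x_i,v_i)\in\mathcal P$. Between collisions,
$$\dot x_i=v_i,\qquad \dot v_i=-x_i/|x_i|^3 .$$
When $x_j=x_i+\varepsilon\omega$ with $|\omega|=1$, the velocities are changed into
$$v_i'=v_i+\big(\omega\cdot(v_j-v_i)\big)\omega,\qquad v_j'=v_j-\big(\omega\cdot(v_j-v_i)\big)\omega. \tag{1.1}$$
A particle whose center reaches $\partial\Omega$ is removed: it has fallen on the central body or left the system. We write $Z_n=(z_1,\dots,z_n)$, $V_n=(v_1,\dots,v_n)$ and
$$\mathcal D_n:=\{Z_n\in\mathcal P^n:\ |x_i-x_j|>\varepsilon\text{ for }i\ne j\}.$$

### 1.2. Kepler orbits

With $\hat x:=x/|x|$, the motion between collisions preserves
$$H:=\tfrac12|v|^2-\frac1{|x|},\qquad L:=x\wedge v,\qquad E:=v\wedge L-\hat x .$$
If $L\neq0$, the orbit lies in the plane $L^\perp$ and has equation
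$$\frac1{|x|}=u(\hat x),\qquad u(e):=\frac{1+E\cdot e}{|L|^2}. \tag{1.2}$$

Let $\mathcal O\subset\mathcal P$ be the open set of states whose orbit is an ellipse contained in $\Omega$. On $\mathcal O$ we have $H<0$ and $|L|^2\ge R_0$, and the period $P=2\pi(-2H)^{-3/2}$ is bounded from above and from below.

Any other state reaches $\partial\Omega$, in both time directions, within a time $t_*$ depending only on $R_0$ and $R_1$. Indeed, if $H\le-1/(4R_1)$ this takes at most one period. Otherwise $\frac{d^2}{dt^2}|x|^2=4H+2/|x|\ge1/R_1$ in $\Omega$.

We denote by $S(t)$ the transport semigroup of this motion, with absorption on $\partial\Omega$. For a function $g$ on $\mathcal P$, we define $\Pi g(z)$ as the time average of $g$ along the orbit of $z$ if $z\in\mathcal O$, and as zero otherwise. Splitting a time interval into periods gives
$$\Big\|\int_{t'}^tS(r)g\,dr-(t-t')\Pi g\Big\|_{L^1}\le C\|g\|_{L^1},\qquad 0\le t'\le t. \tag{1.3}$$

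### 1.3. The orbit-averaged equation

The mean free time is of order
$$T:=\frac1{N\varepsilon^2}.$$
We are interested in the regime $T\to\infty$, and use the kinetic time $\tau=t/T$. The expected limiting equation is
$$\partial_\tau f=\Pi Q(f,f),\qquad f=\Pi f,\qquad f(0)=f_0, \tag{1.4}$$
where
$$Q(f,f)(x,v):=\int_{\mathbf S^2\times\mathbf R^3}\big(\omega\cdot(w-v)\big)_+\big[f(x,v')f(x,w')-f(x,v)f(x,w)\big]\,d\omega\,dw .$$
Since $\Pi Q$ is a bounded quadratic map on $L^\infty(\mathcal O)$, equation (1.4) has a unique local solution for bounded data.

According to (1.4), a given orbit is hit at the rate $N\pi\varepsilon^2\,\Pi\int|v-w|f(x,w)\,dw$ in the original time variable. This is the Öpik–Wetherill collision probability, in the form given by Kessler [15, 21, 10].

## 2. Main results

### 2.1. Statement of the results

We call *admissible* a bounded probability density $f_0$ on $\mathcal P$ such that $f_0=\Pi f_0$. The particles are initially distributed according to
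$$f_{N,0}:=\mathcal Z_N^{-1}\mathbf 1_{\mathcal D_N}f_0^{\otimes N},$$
where $\mathcal Z_N$ is the normalizing constant. We denote by $f_N^{(s)}(t)$ the density of $(z_1,\dots,z_s)$ at time $t$, on the event that none of these particles has been removed.

**Theorem 1.** *Let $f_0$ be admissible. There is $\tau_0>0$, depending only on $R_0$, $R_1$ and $\|f_0\|_\infty$, such that (1.4) has a bounded solution $f$ on $[0,\tau_0]$ and the following holds. If*
$$N\varepsilon^2\to0\quad\text{and}\quad N\varepsilon\to\infty,$$
*then for every $s\ge1$,*
$$\sup_{0\le\tau\le\tau_0}\big\|f_N^{(s)}(T\tau)-f(\tau)^{\otimes s}\big\|_{L^1}\longrightarrow0 .$$

The next statement describes what happens when the second condition is dropped.

**Theorem 2.** (i) *For any admissible $f_0$ there is $C$ such that, for $\varepsilon$ small, $N\varepsilon\le1$ and all $\tau\ge0$,*
$$\big\|f_N^{(1)}(T\tau)-f_0\big\|_{L^1}\le Ce^{C\tau}N\varepsilon .$$

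(ii) *Let $f_0$ be the uniform density on $\mathcal O$, and assume that $\varepsilon\to0$ and $N\varepsilon\to\lambda\in(0,\infty)$. There is $c>0$ such that, for all sufficiently small $\tau>0$,*
$$\liminf\int f_N^{(1)}(T\tau)\,dz\ \ge\ \int f(\tau)\,dz+c\,\frac{\tau^2}\lambda .$$

**Corollary 3.** *Along a sequence with $\varepsilon\to0$ and $N\varepsilon^2\to0$, the conclusion of Theorem 1 holds for all admissible data if and only if $N\varepsilon\to\infty$.*

**Remark 2.1.** The two conditions have a simple meaning. The total cross-section of the particles has to be small compared with the area of the system. Their total diameter has to be large compared with its length.

### 2.2. Background and references

The statistical study of collisions between orbiting bodies goes back to Poincaré [17]. The averaged collision probability was computed by Öpik [15] and Wetherill [21], who assume that the relevant angles are uniformly distributed and invoke secular precession to justify this. Kinetic descriptions of Keplerian swarms were developed by Trulsen [20], and by Goldreich and Tremaine [9] for planetary rings. These works take molecular chaos for granted. To our knowledge, no orbit-averaged kinetic equation had been derived from the dynamics of the interacting bodies, and the conditions under which one holds were not known.

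On the mathematical side, the Boltzmann equation was derived for short times by Lanford [11]; see also [4, 8]. Deng, Hani and Ma [6] reached long times, and their result has been extended to potentials in [7, 16]. All these results concern rectilinear motion between collisions, with $N\varepsilon^2$ bounded from below. Two particles which have just collided then simply move away from each other.

Here they meet the same point again at each revolution, and must be followed for $T$ revolutions, where $T$ may be almost as large as $1/\varepsilon$. Closed orbits are known to invalidate the Boltzmann equation for the magnetic Lorentz gas [1].

### 2.3. New contributions

The series expansion and the uniform bounds of Sections 3 and 4 follow Lanford's method. From Gallagher, Saint-Raymond and Texier [8] we take the estimate on the conditioned data, and the idea of removing at each adjunction a small set of parameters which is stable under microscopic translations. The use of an intermediate expansion of Enskog type is borrowed from Pulvirenti and Simonella [18].

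The new part is the analysis of recollisions over a diverging number of periods. It relies on two observations.

- For two particles which have not collided with each other, it is enough to keep the **orbits** apart as curves. This condition does not involve time.
- For a pair which has just collided, a recollision requires a **resonance** $|pP-qP'|\lesssim\varepsilon$ between the periods, with $p,q\lesssim T$. This has probability of order $\varepsilon T=1/(N\varepsilon)$.

The matching lower bound on resonances gives Theorem 2(ii). It is a count of reduced fractions, of the kind that governs free paths in the periodic Lorentz gas [2, 3, 13].

## 3. Microscopic dynamics and series expansion

Unless otherwise stated, constants depend only on $R_0$, $R_1$ and $\|f_0\|_\infty$. Functions are extended by zero outside their domain.

### 3.1. The $n$-particle flow

Let $\mathbf T_n(t)F(Z_n)$ be the value of $F$ at the configuration obtained by running the $n$-particle dynamics backwards from $Z_n$ for a time $t$. We set it to zero if a particle reaches $\partial\Omega$ in the meantime.

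**Proposition 3.1.** *For almost every initial configuration the motion is defined for all times. On bounded intervals it has finitely many collisions, which are binary, non-grazing, and never simultaneous with another collision or a removal. If the initial law is absolutely continuous, so is the law of any set of surviving particles at a given time.*

*Moreover, for $F,h\ge0$ and $m<n$,*
$$\int F(Z_n)\sum_rh\big(r,Z_n(r\pm)\big)\,dZ_n=\varepsilon^2\int_0^t\!dr\int\big(\omega\cdot(w-v_m)\big)_\pm\,h(r,\cdot)\,\mathbf T_n(r)F\;dZ_{n-1}\,d\omega\,dw. \tag{3.1}$$
*The sum is over the collision times $r<t$ of the pair $(m,n)$ which precede the first removal. The right-hand side is evaluated at $z_n=(x_m+\varepsilon\omega,w)$.*

*Proof.* We recall the classical argument [12, 4], which is not affected by a smooth external force. Restrict to bounded energy and stop the motion at the first removal.

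The flow in $\mathcal D_n$ preserves volume. By Sard's theorem, the trajectories which hit the boundary tangentially, or at a point where two constraints are saturated, form a null set. Along the other ones, Lebesgue measure is the product of the flux measure on the boundary and of $dt$. The reflection (1.1) preserves the flux measure, which is finite.

The map sending a collision to the next one is therefore injective and measure preserving. By Poincaré's recurrence theorem, the flight times along almost every infinite sequence of collisions have an infinite sum. The product structure also gives (3.1).

After a removal, we restart the dynamics of the other particles from a rational time lying between the last collision and the removal. Only countably many preimages of null sets have to be discarded. $\square$

### 3.2. The initial data

**Lemma 3.2** ([8, Section 6.1]). *If $N\varepsilon^3$ is small, then $\mathcal Z_{n-1}\le2\mathcal Z_n$ for $n\le N$, and the marginals of $f_{N,0}$ satisfy*
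$$(1-CnN\varepsilon^3)\,\mathbf 1_{\mathcal D_n}f_0^{\otimes n}\le f_{N,0}^{(n)}\le(1+CN\varepsilon^3)^n\,\mathbf 1_{\mathcal D_n}f_0^{\otimes n}.$$

*Proof.* The spatial density of $f_0$ is bounded, so a ball of radius $\varepsilon$ has mass at most $C\varepsilon^3$. Hence $(1-CN\varepsilon^3)\mathcal Z_{n-1}\le\mathcal Z_n\le\mathcal Z_{n-1}$. On $\mathcal D_n$, the integral over the last $N-n$ particles lies between $\mathcal Z_{N-n}(1-CnN\varepsilon^3)$ and $\mathcal Z_{N-n}$. The result follows. $\square$

### 3.3. Pseudo-trajectories

Given $(v,w,\omega)$, set $a:=\omega\cdot(w-v)$ and
$$(v^-,w^-):=\begin{cases}(v+a\omega,\ w-a\omega)&\text{if }a>0,\\ (v,w)&\text{if }a\le0.\end{cases}$$
In both cases $\omega\cdot(w^--v^-)=-|a|$.

Fix $Z_s$, times $\tau>\tau_1>\dots>\tau_k>0$, indices $m_j\le s+j-1$, and $(\omega_j,w_j)\in\mathbf S^2\times\mathbf R^3$. A *pseudo-trajectory* starts from $Z_s$ at time $T\tau$ and runs backwards. At time $T\tau_j$, a particle is adjoined at $x_{m_j}+\varepsilon\omega_j$ with velocity $w_j$. We record $a_j:=\omega_j\cdot(w_j-v_{m_j})$ and replace $(v_{m_j},w_j)$ by $(v_{m_j}^-,w_j^-)$. The pseudo-trajectory is discarded as soon as a particle lies outside $\Omega$.

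We use two versions of this construction.

- In the *interacting* version, the particles collide with each other between adjunctions, and an adjunction which creates an overlap is discarded.
- In the *free* version, the particles ignore each other except at adjunctions.

For the interacting version we define
$$I_{s,k}(\tau,Z_s):=\sum_{m_1,\dots,m_k}\int\prod_{j=1}^ka_j\;f_{N,0}^{(s+k)}\big(Z_{s+k}(0)\big)\prod_{j=1}^kd\tau_j\,d\omega_j\,dw_j,$$
where discarded pseudo-trajectories contribute zero. We define $I^0_{s,k}$ by the same formula for the free version, with $f_0^{\otimes(s+k)}$ in place of $f_{N,0}^{(s+k)}$.

**Proposition 3.3.** *With $\alpha_{s,k}:=N^{-k}(N-s)\cdots(N-s-k+1)$, we have*
$$f_N^{(s)}(T\tau)=\sum_{k=0}^{N-s}\alpha_{s,k}\,I_{s,k}(\tau).$$

*Proof.* This is the iterated BBGKY hierarchy; see [19] for rigorous derivations in the usual setting. We give a pathwise proof, which accounts for removals.

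Let $t=T\tau$ and let $\varphi$ be bounded on $\mathcal P^s$. Let $\Phi_s(r,Z_s)$ be the value of $\varphi$ at time $t$ for the isolated system started from $Z_s$ at time $r$, with the value zero if a particle is removed. For $n\ge s$, define inductively
$$\Phi_{n+1}(r,Z_{n+1}):=\sum_{r'}\Big[\Phi_n\big(r',Z_n(r'+)\big)-\Phi_n\big(r',Z_n(r'-)\big)\Big].$$
Here the $n+1$ particles evolve in isolation from time $r$. The sum is over the times $r'\in(r,t)$, before the first removal, at which the last particle collides with one of the others.

Let $J=(1,\dots,s,j_1,\dots,j_k)$ be a list of distinct labels. Along the true $N$-particle trajectory, consider $\Psi_J(r):=\Phi_{s+k}(r,Z_J(r))$, set to zero after the first removal in $J$. By Proposition 3.1 this is almost surely well defined. It is piecewise constant, and has no jump at a removal. For $j\notin J$, let $A_{J,j}$ be the sum of its jumps at the collisions of $j$ with a member of $J$.

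For $k=0$ there are no other jumps, so
$$\varphi(Z_s(t))=\Psi_J(0)+\sum_jA_{J,j},$$
where the left-hand side is zero if one of the $s$ particles has been removed. For $k\ge1$ we have $\Psi_J(t)=0$, and the other jumps add up to $-A_J$. Thus
$$A_J=\Psi_J(0)+\sum_{j\notin J}A_{J,j}.$$
Iterating and taking expectations, we find
$$\int\varphi\,f_N^{(s)}(t)=\sum_kN^k\alpha_{s,k}\int\Phi_{s+k}(0,\cdot)\,f_{N,0}^{(s+k)}.$$
Applying (3.1) $k$ times shows that the last integral equals $(\varepsilon^2T)^k\int\varphi\,I_{s,k}(\tau)$. Absolute convergence follows from the same computation with absolute values, and from the estimate in the next section. Since $N\varepsilon^2T=1$, the proposition is proved. $\square$

## 4. Uniform a priori estimates

**Proposition 4.1.** *There is $C_0$ such that, if $N\varepsilon^3$ is small,*
$$|I_{s,k}(\tau,Z_s)|+|I^0_{s,k}(\tau,Z_s)|\le C_0^s\,(C_0\tau)^k\,e^{-|V_s|^2}.$$
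*The same bound holds when the integrands are replaced by their absolute values.*

*Proof.* Set $n=s+k$. The integrand vanishes unless all particles are in $\mathcal O$ at time zero, and their total energy is then negative. By conservation of energy, this forces
$$|V_s|^2+\sum_j|w_j|^2\le2n/R_0. \tag{4.1}$$
Under (4.1), the energy of the particles present at any time is at most $n/R_0$. Hence
$$\sum_i|v_i|^2\le4n/R_0 \tag{4.2}$$
all along the pseudo-trajectory, and $\sum_{m_j}|a_j|\le Cn(1+|w_j|)$.

Bound the indicator of (4.1) by $\exp(2n/R_0-|V_s|^2-\sum_j|w_j|^2)$, and the data by $C^n$. We obtain $C^ne^{-|V_s|^2}(n\tau)^k/k!$, and $n^k/k!\le e^n$. $\square$

From now on we set $\tau_0:=1/(2C_0)$.

## 5. Elimination of recollisions

### 5.1. The recollision estimate

Fix $s$, $k$ and $m_1,\dots,m_k$. We say that a free pseudo-trajectory has an *encounter* if, before it is discarded, two of its particles are at distance at most $\varepsilon$. The contact of a new particle with its parent at the time of adjunction is not counted. In the absence of encounters, the free and interacting pseudo-trajectories coincide.

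Let $\mathcal B$ be the set of parameters $(Z_s,(\tau_j,\omega_j,w_j)_j)$ which satisfy (4.1) and lead to an encounter.

**Proposition 5.1.** *For every $\kappa>0$ there is $K$ such that, if $\varepsilon\le1/K$ and $T\tau\ge K$,*
$$|\mathcal B|\le\tau^k\big(\kappa+K\varepsilon T\tau\big).$$
*For $k=0$ the condition on $T\tau$ is not needed.*

The proof is given in Section 5.3. By (4.2), all speeds are bounded by a number $V$ depending only on $s+k$, and we write $B_V$ for the ball of radius $V$ in $\mathbf R^3$. In the following lemmas, implicit constants may depend on $V$ and on the margins denoted by $\eta,\eta'$.

### 5.2. Geometrical lemmas

Consider two states $z,z'$, with invariants $(L,E)$ and $(L',E')$, and let $u,u'$ be the corresponding functions in (1.2). Set
$$M:=L\wedge L',\qquad G(z,z'):=|M|^2\big(|L'|^2-|L|^2\big)^2-\Big(\big(|L'|^2E-|L|^2E'\big)\cdot M\Big)^2 .$$
The function $G$ is continuous and depends only on the two orbits. If $M\ne0$, the unit vectors $\pm M/|M|$ are called the *nodes* of the pair. For a node $e$,
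$$G=|M|^2|L|^4|L'|^4\;(u-u')(e)\;(u-u')(-e). \tag{5.1}$$

**Lemma 5.2.** *Let $|M|\ge\eta$, and let $y,y'\in\overline\Omega$ be points of the two orbits such that $|y-y'|\le\varepsilon$. Then there is a node $e$ such that*
$$|\hat y-e|+|\hat y'-e|+|u(e)-u'(e)|=O(\varepsilon).$$
*In particular, if $|G(z,z')|\ge\eta$ and $\varepsilon$ is small, the parts of the two orbits lying in $\overline\Omega$ are at distance greater than $\varepsilon$.*

*Proof.* We have $\hat y\cdot L=0$ and $\hat y\cdot L'=O(\varepsilon)$. The vectors $L,L'$ span $M^\perp$ and have Gram determinant $|M|^2$. So $\hat y$, and therefore $\hat y'$, is within $O(\varepsilon)$ of a node.

Since $|L|$ and $|L'|$ are bounded from below, $u$ and $u'$ are Lipschitz. Moreover $u(\hat y)-u'(\hat y')=1/|y|-1/|y'|=O(\varepsilon)$, which proves the first statement.

Finally, $|G|\ge\eta$ implies a lower bound on $|M|$. The last statement then follows from (5.1). $\square$

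We say that $(x,v,w)$ is *$\eta$-nondegenerate* if
$$|x\cdot(v\wedge w)|\ge\eta\quad\text{and}\quad\big||x\wedge v|^2-|x\wedge w|^2\big|\ge\eta .$$

**Lemma 5.3.** *For all $\eta',\kappa>0$ there is $\eta>0$ with the following property. Let $(x,v)$ and $z'$ belong to $\overline{\mathcal O}$, with $|x\cdot L'|\ge\eta'$. For all $(\omega,w)\in\mathbf S^2\times B_V$ outside a set of measure $\kappa$:*

(i) *$|G((x,w^-),z')|\ge\eta$, and if $a>0$ then also $|G((x,v^-),z')|\ge\eta$;*

(ii) *$|a|\ge\eta$, and $(x,v^-,w^-)$ is $\eta$-nondegenerate.*

*Statement* (ii) *does not involve $z'$.*

*Proof.* We first show that the polynomial $\xi\mapsto G((x,\xi),z')$ is nonzero whenever $x\cdot L'\ne0$. Write $\xi=\rho\hat x+\xi_\perp$, with a fixed $\xi_\perp\neq0$ orthogonal to $x$. Then $L$ and $M$ do not depend on $\rho$, while $E\cdot M$ is affine in $\rho$, with slope
$$(\hat x\wedge L)\cdot(L\wedge L')=-|L|^2\,\hat x\cdot L'\ne0.$$
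So $G$ has degree two in $\rho$.

On each of the sets $\{a>0\}$ and $\{a<0\}$, every quantity to be bounded from below is the absolute value of a real-analytic function on the connected manifold $\mathbf S^2\times\mathbf R^3$. None of these functions vanishes identically.

- For (i), the three maps sending $(\omega,w)$ to $w$, $v+a\omega$ and $w-a\omega$ are onto.
- For (ii) with $a<0$, it is enough to note that $x\wedge v\ne0$.
- For (ii) with $a>0$, write $w=v+a\omega+w_\perp$ with $w_\perp\cdot\omega=0$, so that $v^-=v+a\omega$ and $w^-=v+w_\perp$. The terms of highest degree in $(a,w_\perp)$ are $a\,x\cdot(\omega\wedge w_\perp)$ and $a^2|x\wedge\omega|^2-|x\wedge w_\perp|^2$.

The zero sets are therefore null. These functions depend continuously on $(x,v,z')$, which ranges over a compact set. If the measure of their $\eta$-sublevel sets did not tend to zero uniformly, Fatou's lemma along a convergent sequence of parameters would produce a zero set of positive measure. $\square$

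The exceptional set in Lemma 5.3 does not depend on $\varepsilon$. We now turn to the pair formed by a new particle and its parent, whose orbits cannot be kept apart.

**Lemma 5.4.** *Let $(x,v,w)$ be $\eta$-nondegenerate, let $\omega\cdot(w-v)\le-\eta$, and let $\varepsilon$ be small. Let $(x,v)$ and $(x+\varepsilon\omega,w)$ move freely backwards. Assume that after a time $r>0$, and before either has left $\Omega$, they are at distance at most $\varepsilon$.*

*Then both orbits are ellipses lying within $O(\varepsilon)$ of $\Omega$. If $P,P'$ are their periods, there are integers $p,q\ge1$ such that*
$$r=pP+O(\varepsilon)=qP'+O(\varepsilon).$$

*Proof.* We have $M=(x\cdot(v\wedge w))\,x+O(\varepsilon)$, so the nodes are $\pm\hat x+O(\varepsilon)$. By (1.2),
$$u(-\hat x)-u'(-\hat x)=\frac2{|L|^2}-\frac2{|L'|^2}+O(\varepsilon),$$
which is bounded away from zero. By Lemma 5.2, both particles are therefore found after time $r$ in the direction $\hat x+O(\varepsilon)$. The polar angles they have swept are $2\pi p+O(\varepsilon)$ and $2\pi q+O(\varepsilon)$, for some integers $p,q\ge0$.

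In $\Omega$, the angular velocities are bounded from above and from below. If $p=0$ or $q=0$, then $r=O(\varepsilon)$. The component of the relative position along $\omega$ is then at least $\varepsilon+\eta r-O(r^2)>\varepsilon$, a contradiction.

Hence $p,q\ge1$. Each particle has visited all directions of its plane, except for an angle $O(\varepsilon)$, without leaving $\Omega$. Since $u$ and $u'$ are Lipschitz, the orbits are ellipses within $O(\varepsilon)$ of $\Omega$. The bounds on the angular velocities give the expressions for $r$. $\square$

**Lemma 5.5.** *Fix $(x,v)$ and $t\ge1$. Consider the $(\omega,w)\in\mathbf S^2\times B_V$ for which $(x,v^-)$ and $(x+\varepsilon\omega,w^-)$ satisfy the conclusion of Lemma 5.4 with some $r\le t$. They form a set of measure $O(\varepsilon t)$.*

*Proof.* Write $w=v+a\omega+w_\perp$ and fix $(\omega,a)$. Then $v^-$, and hence $P$, is fixed, while $w^--w_\perp$ is a constant vector. As $w_\perp$ ranges over the plane $\omega^\perp$, the image of Lebesgue measure under $w_\perp\mapsto|w^-|^2$ has density at most $\pi$. The relevant periods lie in a fixed compact subset of $(0,\infty)$, so $P'$ also has a bounded density there.

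For each $q\le Ct$, at most $Cq$ values of $p$ are possible. Each of them confines $P'$ to an interval of length $O(\varepsilon/q)$. The total length is $O(\varepsilon t)$, and it remains to integrate in $(\omega,a)$. $\square$

### 5.3. Proof of Proposition 5.1

Call a configuration *$\eta$-good* if $|L_i\wedge L_l|\ge\eta$ for all $i\neq l$, and if its free backward motion, without further adjunctions, has no encounter until time zero.

We prove the following claim by induction on $j$. For every $\kappa>0$ there are $\eta_j>0$ and $K$ such that, outside a set of parameters of measure $\tau^k(\kappa+K\varepsilon T\tau)$, there is no encounter up to the $j$-th adjunction, and the pseudo-trajectory has either been discarded or is $\eta_j$-good just after this adjunction. The case $j=k$ is the proposition.

*Initialization.* By the first paragraph of the proof of Lemma 5.3, $G(z_i,z_l)\ne0$ for almost every $Z_s$. Outside a set of small measure, all these quantities are bounded away from zero. Lemma 5.2 gives the claim for $j=0$.

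*Choice of the time.* Assume that the configuration is $\eta_{j-1}$-good after step $j-1$. If one of its particles is not in $\mathcal O$, the pseudo-trajectory is discarded without encounter within a time $t_*$. We may thus exclude an interval of values of $\tau_j$ of length $t_*/T$, and assume that all particles are in $\mathcal O$.

Let $m=m_j$ and $i\ne m$. The projection of $L_i$ on the plane $L_m^\perp$ has norm at least $c\eta_{j-1}$, and the angular velocity of particle $m$ is bounded from below. Therefore $|x_m\cdot L_i|<\eta'$ during a fraction at most $C\eta'/\eta_{j-1}$ of each period. Excluding these times removes a set of $\tau_j$ of measure at most $C(\eta'/\eta_{j-1})(\tau+1/T)$.

If $\eta'$ is small and $T\tau$ is large, the two excluded sets are an arbitrarily small fraction of $[0,\tau]$.

*Choice of the new particle.* Apply Lemma 5.3 to $(x_m,v_m)$ and to each $z_i$ with $i\ne m$. This excludes a set of $(\omega_j,w_j)$ of arbitrarily small measure and provides a margin $\eta$. By uniform continuity of $G$, the bounds in (i) persist, with margin $\eta/2$, when the new particle is moved from $x_m$ to $x_m+\varepsilon\omega_j$.

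By Lemma 5.2, the new particle never encounters a particle $i\ne m$. The same holds for the parent if its velocity has been changed. Pairs whose trajectories have not been changed are covered by the induction assumption.

For the parent and the new particle, Lemmas 5.4 and 5.5 rule out encounters outside a further set of measure $O(\varepsilon T\tau)$. Finally, (i) and (ii) give lower bounds on $|L_i\wedge L_l|$ for all new pairs of orbits.

The remaining parameters range over bounded sets, so Fubini's theorem completes the induction. $\square$

## 6. Convergence proof

### 6.1. From interacting to free pseudo-trajectories

Outside $\mathcal B$, the two pseudo-trajectories coincide, and if they are not discarded they end in $\mathcal D_{s+k}$. The integrands are bounded and supported in (4.1). Lemma 3.2 and Proposition 5.1 thus give, for $\varepsilon\le1/K$ and $T\tau\ge K$,
$$\big\|I_{s,k}(\tau)-I^0_{s,k}(\tau)\big\|_{L^1}\le C_{s,k}\,\tau^k\Big(\kappa+\frac{K\tau}{N\varepsilon}+N\varepsilon^3\Big), \tag{6.1}$$
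where $K$ depends on $\kappa$, $s$ and $k$.

If $T\tau<K$, this still holds for $k=0$, while for $k\ge1$ both terms are $O(K/T)$ by Proposition 4.1. Under the assumptions of Theorem 1, the left-hand side of (6.1) therefore tends to zero uniformly on $[0,\tau_0]$.

### 6.2. Averaging along the orbits

Only $\varepsilon\to0$ and $T\to\infty$ are used in this paragraph. Set
$$Q_\varepsilon(g,h)(x,v):=\int_{\mathbf S^2\times\mathbf R^3}a\;g(x,v^-)\,h(x+\varepsilon\omega,w^-)\,d\omega\,dw,$$
so that $Q_0(g,g)=Q(g,g)$. Since $S(t)f_0=f_0$, we define $g_0:=f_0$ and
$$g_k(\tau):=\int_0^\tau S\big(T(\tau-\sigma)\big)\sum_{i+l=k-1}Q_\varepsilon(g_i,g_l)(\sigma)\,d\sigma .$$
Then
$$I^0_{s,k}=\sum_{k_1+\dots+k_s=k}g_{k_1}\otimes\dots\otimes g_{k_s}. \tag{6.2}$$
Indeed, both sides equal $f_0^{\otimes s}$ for $k=0$. For $k\geq1$, they satisfy the same recursion, obtained by singling out the largest time variable.

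In particular $g_k=I^0_{1,k}$. It is bounded and has bounded support, uniformly in $\varepsilon$ and $T$.

**Lemma 6.1.** *For each $k$, $g_k\to f_k$ in $C([0,\tau_0];L^1)$, where $f_0$ is the initial datum and*
$$f_k(\tau):=\int_0^\tau\Pi\sum_{i+l=k-1}Q_0(f_i,f_l)(\sigma)\,d\sigma\qquad(k\ge1).$$

*Proof.* For functions with bounded velocity support, the collisional change of variables gives
$$\|Q_\varepsilon(g,h)\|_{L^1}\le C\min\big(\|g\|_{L^1}\|h\|_\infty,\ \|g\|_\infty\|h\|_{L^1}\big),$$
$$\|Q_\varepsilon(g,h)-Q_0(g,h)\|_{L^1}\le C\|g\|_\infty\sup_{|y|\le\varepsilon}\|h(\cdot+y,\cdot)-h\|_{L^1},$$
with $C$ depending on the support. By induction on $k$, the source term in the definition of $g_k$ converges in $C([0,\tau_0];L^1)$ to $F:=\sum Q_0(f_i,f_l)$.

Since $S(t)$ is a contraction of $L^1$, it remains to check that
$$\int_0^\tau S\big(T(\tau-\sigma)\big)F(\sigma)\,d\sigma\longrightarrow\int_0^\tau\Pi F(\sigma)\,d\sigma$$
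uniformly in $\tau$. For step functions $F$, the error is $O(1/T)$ by (1.3). The general case follows by approximation. $\square$

### 6.3. Proof of Theorem 1

By Proposition 4.1 and Lemma 6.1, $\|f_k(\tau)\|_\infty\le C_0(C_0\tau)^k$. The series $f:=\sum_kf_k$ thus converges in $L^\infty(\mathcal O)$ on $[0,\tau_0]$, and its sum solves (1.4).

In the expansion of Proposition 3.3 we have $0\le\alpha_{s,k}\le1$ and $\alpha_{s,k}\to1$, and the $k$-th term has $L^1$ norm at most $C^s2^{-k}$. By (6.1), (6.2) and Lemma 6.1, this term converges uniformly on $[0,\tau_0]$ to
$$\sum_{k_1+\dots+k_s=k}f_{k_1}\otimes\dots\otimes f_{k_s}.$$
Summing over $k$ gives $f^{\otimes s}$. Theorem 1 is proved. $\square$

## 7. Sharpness of the threshold

### 7.1. Too few crossing orbits: proof of Theorem 2(i)

We use two volume estimates.

First, let $\Gamma$ be an orbit in $\mathcal O$. Then
$$\big|\{z\in\mathcal O:\ \text{the orbit of }z\text{ comes within }\varepsilon\text{ of }\Gamma\}\big|\le C\varepsilon. \tag{7.1}$$
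Indeed, such an orbit spends a fraction at least $c\varepsilon$ of its period within $2\varepsilon$ of $\Gamma$. That neighbourhood has volume $O(\varepsilon^2)$, and the Kepler flow preserves measure.

Second, let $y$ be a Lipschitz path on a time interval $I$, and let $x(r)$ be the Kepler motion issued from $z$. Then
$$\big|\{z\in\mathcal O:\ |x(r)-y(r)|\le\varepsilon\text{ for some }r\in I\}\big|\le C\varepsilon^3+C\varepsilon^2\int_I(1+|\dot y|)\,dr. \tag{7.2}$$
To see this, cut $I$ into intervals on which $\int(1+|\dot y|)\le\varepsilon$. On each of them, the event confines $x$ to a ball of radius $C\varepsilon$ at a fixed time.

For $n\le N$, let $p_n(t)$ be the probability that particle 1 has collided by time $t$ in the system of $n$ particles. By Lemma 3.2, $f_{n,0}\le2f_0\otimes f_{n-1,0}$. Until particle 1 collides, it moves on its initial orbit, and the others move as if it were absent.

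If its first partner has not collided before, the two initial orbits come within $\varepsilon$ of each other. By (7.1), this has probability at most $Cn\varepsilon$.

Otherwise we apply (7.2) to the paths of the other particles after their first collision. Let $\nu(r)$ be the number of these particles which have collided by time $r$. Their energies, counted at the time of removal for those which have been removed, have a nonpositive sum. So the survivors among them satisfy $\sum|v_j|^2\le2\nu(r)/R_0$, and hence $\sum(1+|v_j|)\le C\nu(r)$.

Altogether,
$$p_n(t)\le CN\varepsilon+CN\varepsilon^2\int_0^tp_{n-1}(r)\,dr .$$
Gronwall's lemma applied to $\max_{n\le N}p_n$ gives $p_N(T\tau)\le Ce^{C\tau}N\varepsilon$.

Since $f_0$ is invariant under the Kepler flow, and $\|f_{N,0}^{(1)}-f_0\|_{L^1}\le CN\varepsilon^3$, the result follows. $\square$

### 7.2. The critical regime: proof of Theorem 2(ii)

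Here $f_0=c_0\mathbf 1_{\mathcal O}$, $\varepsilon T\to1/\lambda$, and $\tau$ is small and fixed. We compare the masses of $I_{1,k}$ and $I^0_{1,k}$.

For $k=0$ the masses are equal. For $k=2$, by (6.1), they differ by at most $C\tau^2(\kappa+K\tau/\lambda)+o(1)$. The terms $k\ge3$ contribute $O(\tau^3)$. By Lemma 6.1, the masses of the free terms add up to $\int f(\tau)+o(1)$.

It is therefore enough to prove that, for $\tau\le c\lambda$,
$$\Delta:=\int\big(I_{1,1}-I^0_{1,1}\big)(\tau)\,dz\ \ge\ c\,\frac{\tau^2}{\lambda}-o(1). \tag{7.3}$$
One then chooses $\kappa$ small, and $\tau$ small depending on $\kappa$ and $\lambda$.

*Step 1: the correction has a sign.* Let $\chi_\sigma(z)$ indicate that the forward motion of $z$ stays in $\Omega$ for a time $T(\tau-\sigma)$. Then $\chi_\sigma=\mathbf 1_{\mathcal O}$ as soon as $T(\tau-\sigma)>t_*$. Writing the gain term in incoming variables, we get
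$$\Delta=\int_0^\tau\!d\sigma\int_{a<0}|a|\,\big(\chi_\sigma(x,v)-\chi_\sigma(x,v')\big)\Big(f_0^{\otimes2}-\mathbf T_2(T\sigma)f^{(2)}_{N,0}\Big)\,dx\,dv\,d\omega\,dw,$$
where the last factor is evaluated at $(x,v,x+\varepsilon\omega,w)$. The integrand is bounded and has bounded support.

For almost every value of the parameters, $(x,v,w)$ is $\eta$-nondegenerate for some $\eta>0$, and each of the orbits of $(x,v)$ and $(x,w)$ either lies in $\Omega$ or leaves $\overline\Omega$.

- If one of them leaves $\overline\Omega$, Lemma 5.4 rules out a recollision for small $\varepsilon$. Both terms in the last factor then vanish.
- If both lie in $\Omega$, the last factor is at least $-o(1)$ by Lemma 3.2. The factor before it converges to $\mathbf 1_{(x,v')\notin\mathcal O}$.

Let $\mathcal U$ be any fixed set of parameters on which $a<0$, $(x,v)\in\mathcal O$, $(x,w)\in\mathcal O$ and $(x,v')\notin\mathcal O$. We obtain
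$$\Delta\ge c_0^2\int_{\tau/2}^\tau d\sigma\int_{\mathcal U}|a|\;\mathbf 1\big\{\text{the backward two-body motion leaves }\Omega\text{ within time }T\sigma\big\}-o(1). \tag{7.4}$$

*Step 2: choice of $\mathcal U$.* Set $U:=w-v$ and $\tilde\omega:=\omega-2aU/|U|^2$. Let $(v^\sharp,w^\sharp)$ be the image of $(v,w)$ under (1.1) with normal $\tilde\omega$. Consider two opposite circular orbits:
$$x=(R,0,0),\qquad v=-w=(0,R^{-1/2},0),\qquad\omega=(1,1,0)/\sqrt2,\qquad R_0<R<R_1 .$$
For these values $a<0$, and both $v'$ and $v^\sharp$ are parallel to $x$.

By Lemma 5.3(ii), and since $\omega\mapsto\tilde\omega$ preserves measure, there are arbitrarily close parameters for which both $(x,v,w)$ and $(x,v^\sharp,w^\sharp)$ are nondegenerate. We take for $\mathcal U$ a small compact neighbourhood of such a point, which is a product in the variables $(x,v,\omega,w/|w|,|w|)$. On $\mathcal U$, the conditions of Step 1 and the nondegeneracy conditions hold with uniform margins, and $|x\wedge v^\sharp|^2\le R_0/2$.

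*Step 3: counting resonances.* Fix all variables in $\mathcal U$ except $|w|$. The period $P$ of $(x,v)$ is then fixed. The period $P'$ of $(x+\varepsilon\omega,w)$ is a bi-Lipschitz function of $|w|$, and ranges over an interval $J$ whose length is bounded from below.

Let $q_0:=c_1T\tau$, with $c_1$ so small that $q_0P'\le T\tau/4$. Let $\delta>0$ be a small constant, to be chosen in Step 4. Consider the values $P'\in J$ such that
$$|pP-qP'|\le\delta\varepsilon\quad\text{for some coprime }p,q\text{ with }q_0/2\le q\le q_0. \tag{7.5}$$
Since $q_0\to\infty$, at least $cq_0^2$ coprime pairs have $pP/q$ in the middle half of $J$. This is the usual count of primitive lattice points in a dilated convex region.

Each such pair contributes an interval of length at least $2\delta\varepsilon/q_0$. Distinct fractions differ by at least $q_0^{-2}$, and $\varepsilon q_0=O(\tau/\lambda)$ is small, so these intervals are disjoint. The set (7.5) therefore has measure at least $c\delta\varepsilon q_0\ge c'\tau/\lambda$.

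*Step 4: a resonance produces a removal.* Assume (7.5), and consider an encounter of the free backward motions at a time $r\le pP+1$. Lemma 5.4 provides integers $p',q'\ge1$ with $|p'P-q'P'|=O(\varepsilon)$ and $q'=O(q_0)$. Then
$$|pq'-qp'|\,P\le q'|pP-qP'|+q\,|p'P-q'P'|=O(\tau/\lambda).$$
For $\tau/\lambda$ small, this forces $pq'=qp'$. Since $p$ and $q$ are coprime, no encounter occurs before the time $pP-O(\varepsilon)$.

At the backward time $r=pP+\varepsilon\rho$, with $\rho$ bounded, the relative position is
$$\varepsilon\big(\omega-\rho U+O(\delta)+O(\varepsilon)\big).$$
As $\rho$ increases, the point $\omega-\rho U$ enters the unit ball transversally at $\rho=2a/|U|^2$, where it equals $\tilde\omega$. For $\delta$ and $\varepsilon$ small, the first backward collision thus takes place within $O(\varepsilon)$ of $x$, with normal $\tilde\omega+O(\delta+\varepsilon)$. It produces velocities close to $(v^\sharp,w^\sharp)$.

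The first particle now has $|L|^2\le2R_0/3$, so its orbit does not stay within $O(\varepsilon)$ of $\Omega$. By Lemma 5.4 there is no further collision, and the pair leaves $\Omega$ within an additional time $t_*$. The total time is less than $T\tau/2$.

The indicator in (7.4) is therefore equal to one on the set (7.5), for every $\sigma\in[\tau/2,\tau]$. This proves (7.3), and Theorem 2 follows. $\square$

### 7.3. Proof of Corollary 3

The condition is sufficient by Theorem 1. If it fails, extract a subsequence along which $N\varepsilon\to\lambda<\infty$, and take $f_0$ uniform on $\mathcal O$.

If $\lambda>0$, Theorem 2(ii) contradicts the convergence. If $\lambda=0$, Theorem 2(i) gives $f_N^{(1)}(T\tau)\to f_0$. However $f$ is not stationary, since with $\mathcal U$ as above
$$\frac d{d\tau}\int f\,dz\,\Big|_{\tau=0}\le-c_0^2\int_{\mathcal U}|a|<0 .\qquad\square$$

## 8. Concluding remarks

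### 8.1. On the time of validity

Theorem 1 covers a diverging number of revolutions, but only a fraction of the mean free time. This restriction comes from Proposition 4.1 alone. We have not examined whether the methods of [6] can remove it.

### 8.2. The critical regime

When $N\varepsilon\to\lambda\in(0,\infty)$, we have shown that (1.4) fails, but we have not identified the limit. The phases of two particles on crossing orbits follow a linear flow on a two-dimensional torus, with an obstacle of size $\varepsilon$. We therefore expect a kinetic equation with memory, involving the transition kernel of the periodic Lorentz gas [3, 13].

### 8.3. More general models

Collisions in planetary rings are inelastic. Proposition 3.3 and the bounds of Section 4 use the preservation of phase volume, so that case requires another a priori estimate. We have also assumed that the initial phases are uniformly distributed on each orbit; for other data only weak convergence can be expected. Finally, it would be interesting to determine how much precession, as present for instance in the solar system [14], is needed to restore (1.4) below the threshold.
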